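\documentclass{article}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathbb M}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\ft}{\mathsf t}
\newcommand{\wt}{\langle x\rangle}
\newcommand{\dl}{\frac{d\ell}{\ell}}
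\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{A priori bounds and global solutions for sine-Gordon systems in the full subcritical regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study systems of $n$ heat equations in two space dimensions, driven by space-time white noise and coupled through a trigonometric polynomial with frequencies $q\in\R^n$, in the full subcritical regime $|q|^2<8\pi$. For every real trigonometric potential in this regime, we prove that the renormalised massive Langevin dynamics on the torus is global from every initial condition. It converges in total variation to a unique invariant measure, which is the limit of the regularised Gibbs measures. For odd non-linearities that need no counterterms beyond Wick ordering, gradient or not, we prove a pathwise a priori bound and obtain a global stochastic flow on the whole plane. This class contains the sine-Gordon models of all simply laced root systems, at any coupling. The proofs include the local theory and use no maximum principle.
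\end{abstract}

\section{Introduction}

This paper concerns global solutions $\Phi=(\Phi^1,\dots,\Phi^n)$ of the system
\begin{equation}\label{eq:formal}
(\partial_t-\Delta+m^2)\Phi=\sum_{q\in\cQ}a_q\,e^{iq\cdot\Phi}+\sqrt2\,\zeta
\qquad\text{on }(0,\infty)\times\M .
\end{equation}
Here $\M$ is the plane or the torus $\T^2=(\R/2\pi\mathbb Z)^2$, $m\geq0$, and $\zeta$ is an $\R^n$-valued space-time white noise. The set of \emph{charges} $\cQ=-\cQ\subset\R^n\setminus\{0\}$ is finite, and $a_{-q}=\bar a_q\in\mathbb C^n$. Solutions are distributions, so the non-linearity has to be renormalised. We assume throughout that the system is subcritical, that is, $|q|^2<8\pi$ for all $q\in\cQ$. If $a_q=-iq\lambda_q$, then \eqref{eq:formal} is the stochastic quantisation equation of the Euclidean field theory with potential $\sum_q\lambda_qe^{iq\cdot\Phi}$.

The case $n=1$, $\cQ=\{\pm\beta\}$ is the dynamical sine-Gordon model. Its local theory is due to Hairer and Shen \cite{HS16} for $\beta^2<16\pi/3$, and to Chandra, Hairer and Shen \cite{CHS18} for $\beta^2<8\pi$. Chandra, Feltes and Weber \cite{CFW26} obtained the first global solutions beyond $4\pi$ from their a priori bounds for the generalised parabolic Anderson model; see \cite{SZZ26} for that model on the plane. Bringmann and Cao \cite{BC26} reached $6\pi$. Esquivel and Schwarzfischer \cite{ES26} then covered the full subcritical regime on the torus. The scalar measure in finite volume is constructed for $\beta^2<8\pi$ in \cite{Pel25,BRV26}, where its long history is described, and its logarithmic Sobolev inequality is proved in \cite{Rad26}.

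These results leave systems open. The bounds of \cite{CFW26,ES26} rest on the maximum or comparison principle, which is not available for $n\geq2$. The local theory of \cite{CHS18} rests on the cancellations between the two charges $\pm\beta$. In general, three charges can add up to zero, and a cluster of charges can produce a new charge with a divergent coefficient. Such models appear in physics as vector Coulomb gases, for instance in two-dimensional melting \cite{NH79}, and as multi-vertex sine-Gordon models \cite{Yan21}. To our knowledge, neither the local dynamics nor the measure had been constructed for them in the full subcritical regime. We construct both, and show that the dynamics is global.

We need some notation to state the results. Write $\cL=\partial_t-\Delta+m^2$ and $P_t=e^{t(\Delta-m^2)}$. Let $Z$ be the stationary Gaussian field $\cL^{-1}(\sqrt2\zeta-S)$, where $S=0$ if $m>0$. If $m=0$, we let $S=\sqrt2\,\chi_0*\zeta$, where the space-time Fourier transform $\hat\chi_0\in C_c^\infty(\R^3)$ is real, even in each variable and equal to one near the origin. Fix an even probability density $\rho\in C_c^\infty(\R^2)$ supported in the unit ball. For $\eps\in\{2^{-j}:j\geq2\}$ and $Q\in\R^n$, put $\rho_\eps=\eps^{-2}\rho(\cdot/\eps)$ and
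\[
W^\eps_Q[\Phi]=\exp\Big(iQ\cdot\rho_\eps*\Phi+\tfrac12\E\big(Q\cdot\rho_\eps*Z(0)\big)^2\Big),
\qquad d_Q=\frac{|Q|^2}{4\pi},\qquad y_Q=2-d_Q .
\]
The \emph{type} of a list $q_1,\dots,q_k\in\cQ$ is
\[
\alpha=(k,Q,y),\qquad Q=q_1+\dots+q_k,\qquad y=y_{q_1}+\dots+y_{q_k}.
\]
Types are added componentwise, and the letters $k,Q,y$ always refer to the type at hand. A type is \emph{elementary} if $k=1$. It is \emph{divergent} if $k\geq2$ and $y\leq y_Q$. There are finitely many divergent types. The renormalised equation is
\begin{equation}\label{eq:main}
\cL\Phi^\eps=F^\eps[\Phi^\eps]+\sqrt2\,\zeta,\qquad
F^\eps[\Phi]=\sum_\alpha a^\eps_\alpha\;\rho_\eps*W^\eps_Q[\Phi],\qquad\Phi^\eps(0)=\Phi_0 .
\end{equation}
Here $a_\alpha^\eps=a_q$ for $\alpha=(1,q,y_q)$, and $a^\eps_\alpha=0$ unless $\alpha$ is elementary or divergent. We work under one of two assumptions.

\begin{assumption}[odd case]\label{as:odd}
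We have $a_{-q}=-a_q$ for all $q$, and every divergent type has $Q=0$. We set $a^\eps_\alpha=0$ for all divergent $\alpha$.
\end{assumption}

The non-linearity is then $\sum_qb_q\sin(q\cdot\Phi)$, with arbitrary vectors $b_q\in\R^n$. The condition on types holds if all charges are shortest non-zero vectors of a lattice, since then $y_Q\leq y_q<ky_q$ for $Q\neq0$ and $k\geq2$. So it holds for the root systems of type $A$, $D$ and $E$ with any root length $\beta<\sqrt{8\pi}$. The scalar model is $A_1$.

\begin{assumption}[gradient case]\label{as:grad}
We have $\M=\T^2$, $m>0$ and $a_q=-iq\lambda_q$, with $\lambda_{-q}=\bar\lambda_q$. We set $a^\eps_\alpha=-iQ\lambda^\eps_\alpha$, with $\lambda^\eps_\alpha$ as defined below.
\end{assumption}

Take formal variables with $\ft^{\alpha_1}\ft^{\alpha_2}=\ft^{\alpha_1+\alpha_2}$ and put $\cV^\eps_\ft[\Phi]=\sum_\alpha\ft^\alpha\lambda^\eps_\alpha\int_{\T^2}W^\eps_Q[\Phi]$. The sum runs over elementary and divergent types, and $\lambda^\eps_\alpha=\lambda_q$ for the elementary ones. Let $\mu^0$ be the Gaussian measure with covariance $(m^2-\Delta)^{-1}$. We require that
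\begin{equation}\label{eq:norm}
\text{the coefficient of $\ft^\alpha$ in }\ \log\int e^{-\cV^\eps_\ft}d\mu^0\ \text{ vanishes for every divergent $\alpha$.}
\end{equation}
This determines the $\lambda^\eps_\alpha$ by induction on $k$. Setting all $\ft^\alpha$ equal to one gives a real potential $\cV^\eps$. The Gibbs measure $\mu^\eps\propto e^{-\cV^\eps}\mu^0$ is invariant for \eqref{eq:main}, which is a gradient system with a bounded smooth potential \cite[Sec.~8.6]{DZ96}. For example, the potential $\cos2\beta\Phi+\cos3\beta\Phi$ has a divergent type of charge $\beta$ when $2\pi/3\leq\beta^2<8\pi/9$.

Put $\wt=(1+|x|^2)^{1/2}$ on the plane and $\wt=1$ on the torus. Our state space is the separable Fr\'echet space $\cC$ of $\R^n$-valued tempered distributions $f$ with
\[
\|f\|_\eta:=\sup_{0<t\leq1}\sup_x\;t^{\eta/2}\wt^{-\eta}|e^{t\Delta}f(x)|<\infty\qquad\text{for all }\eta>0 .
\]
Standard Gaussian estimates show that $\sup_{|t|\leq T}\|Z(t)\|_\eta$ has moments of all orders. Since $F^\eps$ is bounded and Lipschitz in the supremum norm, \eqref{eq:main} has a unique global solution for each $\Phi_0\in\cC$. We set
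\[
\delta=\tfrac12\min_{q\in\cQ}y_q\in(0,1).
\]

The first result bounds the effect of the non-linearity by a power of the initial condition that is less than one.

\begin{theorem}\label{thm:apriori}
Let Assumption \ref{as:odd} hold, and let $T\geq1$ and $0<\eta\leq\delta/16$. There are a constant $C$ and a random variable $X\geq1$ with moments of all orders such that, almost surely, for all $\eps$ and all $\Phi_0\in\cC$, the function $u=\Phi^\eps-Z$ satisfies
\begin{equation}\label{eq:apriori}
\sup_{0<t\leq T}\,\sup_{x\in\M}\;\wt^{-\eta}\,|u(t,x)-P_tu_0(x)|\leq C\big(X\|u_0\|_\eta^{1-\delta/2}+X^{4/\delta}\big),
\qquad u_0=\Phi_0-Z(0).
\end{equation}
\end{theorem}

\begin{theorem}[global flow]\label{thm:flow}
Let Assumption \ref{as:odd} hold. Almost surely, for every starting time $s\in\R$ and every initial condition in $\cC$, the functions $\Phi^\eps-Z$ converge locally uniformly on $(s,\infty)\times\M$ as $\eps\to0$. The limits define continuous maps $\phi_{t,s}:\cC\to\cC$, with $\phi_{t,s}=\phi_{t,r}\circ\phi_{r,s}$ for all $s\leq r\leq t$. If $m>0$, then $\sup_{t\geq0}\E\|\phi_{t,0}(\Phi_0)\|^p_\eta<\infty$ for all $p,\eta>0$ and $\Phi_0\in\cC$, and the flow has a translation invariant stationary measure.
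\end{theorem}

The third result applies to every subcritical trigonometric potential. It assumes no symmetry, no smallness and no arithmetic property of the charges.

\begin{theorem}[stochastic quantisation]\label{thm:grad}
Let Assumption \ref{as:grad} hold.
\begin{enumerate}
\item[(i)] For every $\Phi_0\in\cC$, the functions $\Phi^\eps-Z$ converge in probability, locally uniformly on $(0,\infty)\times\T^2$. The limit $\Phi$ of $\Phi^\eps$ is a Feller Markov process on $\cC$.
\item[(ii)] The measures $\mu^\eps$ converge weakly on $\cC$ to the unique invariant measure $\mu$ of this process. For every $\Phi_0\in\cC$, the law of $\Phi(t)$ converges to $\mu$ in total variation as $t\to\infty$.
\item[(iii)] Let $\mu^\eps_L$ be the Gibbs measure with the same potential density as $\mu^\eps$ on the torus of side $L$. The family $\{\mu^\eps_L\}_{\eps,\,L\geq2\pi}$ is tight on $\mathcal S'(\R^2;\R^n)$.
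\end{enumerate}
\end{theorem}

\begin{remark}
In Theorem \ref{thm:grad} the exceptional null set may depend on $\Phi_0$, and we do not obtain a flow in that generality. We do not address uniqueness or the Osterwalder--Schrader axioms in infinite volume. The cut-off in \eqref{eq:main} is placed on the non-linearity because this preserves the gradient structure. We do not compare it with other regularisations.
\end{remark}

\subsection{Organisation of the article}

Section \ref{sec:strategy} explains the ideas. Section \ref{sec:setup} defines the effective force and states the stochastic estimates. Section \ref{sec:interior} turns them into an interior estimate, from which Theorems \ref{thm:apriori} and \ref{thm:flow} are deduced in Section \ref{sec:large}. Theorem \ref{thm:grad} is proved in Section \ref{sec:grad}. The stochastic estimates are proved in Appendix \ref{app:stoch}.

\section{Strategy of the proof}\label{sec:strategy}

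The usual local theory gives information of the following kind. If $u=\Phi-Z$ is within distance one of a constant on a small parabolic box of size $r$, then the non-linearity, averaged over that box, has size at most $r^{\delta-2}$. If $u$ has a large slope $p$, one has to take $r\approx|p|^{-1}$, and the bound $|p|^{2-\delta}$ is superlinear. In \cite{CFW26} the worst terms of this kind are written as a transport term, which the maximum principle ignores.

In the odd case we prove the same estimate when $u$ is close to an \emph{affine} function, with essentially no dependence on the slope. The admissible scale is then set by the second derivatives of $u$. If these have size $M^2$, we may take $r\approx M^{-1}$. The averaged non-linearity has size $M^{2-\delta}$, and up to a logarithm so do the second derivatives that it produces. Since $M^{2-\delta}\ll M^2$, the estimate closes.

To see why the slope is harmless, expand the non-linearity in powers of the couplings. The term of type $\alpha$ is an integral, with respect to $d\ell/\ell$, of functionals of range $\ell$ and size $\ell^{y-2}$. Averaging such a functional at a scale $r\gg\ell$ gains, up to an arbitrarily small loss, the factor $(\ell/r)^{\min(d_Q,2)}$. The gain improves to $(\ell/r)^2$ if the mean of the functional vanishes. So only the means of the divergent types cause difficulty. In the odd case these types have $Q=0$. The map $\Phi(t,x)\mapsto-\Phi(t,-x)$ fixes every linear function of $x$ and reverses the sign of the mean, which is therefore zero at every slope.

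This argument does not apply to charged divergent types, or to potentials without symmetry. There we use reversibility. It implies that the counterterms \eqref{eq:norm} also renormalise the dynamics. We then bound the measures $\mu^\eps$ uniformly, deduce global bounds in equilibrium as in Bourgain's argument \cite{Bou94}, and transfer them to every initial condition by a change of measure.

Several tools come from earlier work. The effective force and its flow equation are due to Duch \cite{Duc25}, following Kupiainen \cite{Kup16}; see \cite{CF24} for non-polynomial equations. The linear equation for the remainder in Section \ref{sec:interior} follows \cite{DGR23}. Uniform estimates for stochastic objects modified by a background field appear, for the scalar model below $6\pi$, in \cite{BC26}. Cancellations from charge conjugation are central to \cite{CHS18,BRV26}. Our bound on $\mu^\eps$ combines a truncated Polchinski flow \cite{GM24,Mey26}, Girsanov's theorem \cite{BG21,LRV23} and large field cut-offs in the tradition of \cite{BGN82}. The control that compares two initial conditions is of the kind used in \cite{HM18}.

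\section{Setup}\label{sec:setup}

Fix $T\geq1$ and $0<\eta\leq\delta/16$, and put $\bar k=\lceil3/\delta\rceil$. Every type has $y\geq2k\delta$, and every divergent type has $k\leq\bar k$. Functions on the torus are identified with periodic functions. Constants in $\lesssim$ are deterministic. They do not depend on $\eps$, on scales, on base points or on the solution. We write $\ell^{a-}$ for a bound that holds with $\ell^{a-\kappa}$ for every $\kappa>0$. The class of \emph{backgrounds} $\cA$ consists of the real affine functions $A(t,x)=c+px$ in the odd case, and of the real constants in the gradient case.

For $z=(t,x)$ let $B(z,\ell)=[t-\ell^2,t]\times(x+[-\ell,\ell]^2)$. Time derivatives count twice in the degree $|\beta|$ of a multi-index. Given a large integer $N$, put
\begin{gather*}
\|h\|_{z,\ell}=\max_{|\beta|\leq N}\ell^{|\beta|}\sup_{B(z,N\ell)}|\partial^\beta h|,\qquad \|h\|_{*,\ell}=\sup_z\|h\|_{z,\ell},\\
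[f]_{z,\ell}=\sup\big\{|\langle f,\psi\rangle|:\psi\in C^\infty(\R^3),\ \operatorname{supp}\psi\subset B(z,\ell),\ \|\psi\|_{*,\ell}\leq\ell^{-4}\big\}.
\end{gather*}
Let $G$ be the heat kernel of $\cL$ on $\R\times\R^2$. Fix a smooth $\chi$, even in each variable, supported in $[-1,1]^3$ and equal to one near the origin. For $\ell\leq1$ set $G_\ell(t,x)=G(t,x)\chi(t/\ell^2,x/\ell)$ and $\dot G_\ell=\ell\partial_\ell G_\ell$. The kernels $\dot G_\ell$ and $K_\ell=\delta_0-\cL G_\ell$ are smooth and supported in $-B(0,\ell)$, with $\|\dot G_\ell\|_{*,\ell}\lesssim\ell^{-2}$ and $\|K_\ell\|_{*,\ell}\lesssim\ell^{-4}$. For $s\leq\ell$ we have
\begin{equation}\label{eq:basic}
[f]_{z,\ell}\lesssim\sup_{w\in B(z,\ell)}[f]_{w,s},\qquad
\|\dot G_\ell*f\|_{z,\ell}\lesssim\ell^2\sup_{w\in B(z,N\ell)}[f]_{w,\ell}.
\end{equation}
The first bound comes from a partition of unity at scale $s$. Its supremum can therefore be replaced by an average over $O((\ell/s)^4)$ fixed points.

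A \emph{local functional at scale $\ell$} is a map $\Phi\mapsto\cF[\Phi]$ with values in continuous functions and with three properties. It commutes with translations, it is entire under smooth complex perturbations of $\Phi$, and $\cF[\Phi](z)$ depends only on $\Phi$ in $B(z,C\ell)$. It has \emph{charge} $Q$ if $\cF[\Phi+c]=e^{iQ\cdot c}\cF[\Phi]$ for constants $c$. We measure it by
\[
\tn{\cF}_{z,\ell,A}=\sup_{h\in C^\infty(\R^3;\mathbb C^n)}e^{-N\|h\|_{z,\ell}}\big[\cF[Z+A+h]\big]_{z,\ell},\qquad A\in\cA .
\]
By Cauchy's estimates, this quantity also controls all derivatives of $\cF$ in $h$.

Put $F^\alpha=a^\eps_\alpha\rho_\eps*W^\eps_Q$. Define $F^\alpha_\ell=F^{\alpha,\eps}_\ell$ by letting $f=\sum_\alpha\ft^\alpha F^\alpha_\ell[\varphi]$ be the formal solution of
\begin{equation}\label{eq:eff}
f=\sum_\alpha\ft^\alpha F^\alpha[\varphi+G_\ell*f].
\end{equation}
Taylor expansion determines these coefficients by induction on $k$. It shows that $F^\alpha_\ell$ is a local functional at scale $\ell\vee\eps$ with charge $Q$. Differentiating \eqref{eq:eff} in $\ell$ and in $\varphi$, and comparing the results, gives the flow equation
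\begin{equation}\label{eq:flow}
\ell\partial_\ell F^\alpha_\ell[\varphi]=B^\alpha_\ell[\varphi]:=\sum_{\alpha_1+\alpha_2=\alpha}DF^{\alpha_1}_\ell[\varphi]\big(\dot G_\ell*F^{\alpha_2}_\ell[\varphi]\big).
\end{equation}

\begin{proposition}[stochastic estimates]\label{prop:stoch}
Under either assumption there are $\theta\in(0,\delta/2)$, an integer $N$ and a random variable $X\geq1$ with moments of all orders such that the following holds with $X_z=X\wt^{\eta\delta/4}$. For all types with $k\leq\bar k$, all $\eps'\leq\eps\leq\ell\leq1$, all $z$ with $|t|\leq T$ and all $A\in\cA$ with $|\partial_{x_i}A|\leq\ell^{-3}$,
\begin{equation}\label{eq:stoch}
\tn{F^{\alpha,\eps}_\ell}_{z,\ell,A}\leq X_z\ell^{k\delta+\theta-2},\qquad
\tn{F^{\alpha,\eps}_\ell-F^{\alpha,\eps'}_\ell}_{z,\ell,A}\leq X_z\eps^\theta\ell^{k\delta-2},\qquad\|S\|_{z,1}\leq X_z .
\end{equation}
Moreover, for $0\leq\ell\leq\eps$ and every real field $\Phi$,
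\begin{equation}\label{eq:point}
|F^\alpha_\ell[\Phi+h](z)|\lesssim\eps^{k\delta+\theta-2}\exp\Big(C\sup_{B(z,C\eps)}|h|\Big).
\end{equation}
\end{proposition}

\section{Interior estimate}\label{sec:interior}

From now on a \emph{solution} is a function $u=\Phi^\eps-Z$. It satisfies
\[
\cL u=f+S,\qquad f=F^\eps[Z+u].
\]
Let $r\leq1$ and $B(z,r)\subset(0,T]\times\R^2$. We call $u$ \emph{flat} on $B(z,r)$ if there is $A\in\cA$ with $|u-A|\leq3$ and $|A|\leq r^{-2}$ on this box. Flatness is preserved when $r$ decreases.

\begin{theorem}[interior estimate]\label{thm:interior}
There is $c_0\in(0,1)$ with the following property. If $X_zr^\delta\leq c_0$ and $u$ is flat on $B(z,r)$, then
\begin{equation}\label{eq:int1}
[f]_{z,\ell}\lesssim X_z\ell^{\delta+\theta-2}\qquad\text{for all }\ell\leq c_0r .
\end{equation}
Let $u'$ be another solution, with cut-off $\eps'\leq\eps$, that is flat on $B(z,r)$. Then, for the same $\ell$,
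\begin{equation}\label{eq:int2}
[f-f']_{z,\ell}\lesssim X_z\ell^{\delta-2}\min(1,\cD),\qquad
\cD=\eps^\theta\mathbf 1_{\eps'\neq\eps}+\sup_{B(z,r)+\{0\}\times[-2,2]^2}|u-u'| .
\end{equation}
\end{theorem}

\begin{proof}
For $\ell\leq\eps$, \eqref{eq:int1} follows from \eqref{eq:point} for $F^\alpha_0=F^\alpha$. So let $\ell\geq\eps$. For $w\in B(z,r)$ let $r_w$ be the largest radius with $B(w,r_w)\subset B(z,r)$. Note that $r_{w'}\geq r_w-s$ for $w'\in B(w,s)$. Fix $C_0\geq2N+2$ larger than the range constants of all functionals below. We call $(w,\ell)$ \emph{admissible} if $\eps\leq\ell\leq r_w/C_0$.

\emph{Step 1: the remainder.} Put
\[
F_\ell=\sum_{k\leq\bar k}F^\alpha_\ell,\qquad v_\ell=u-G_\ell*f,\qquad R_\ell=f-F_\ell[Z+v_\ell].
\]
The equation gives $v_\ell-A=K_\ell*(u-A)+G_\ell*(S-m^2A)$. Hence $\|v_\ell-A\|_{w,\ell}\lesssim1$ for admissible pairs. Since $|\partial_{x_i}A|\leq r^{-3}$, we may apply \eqref{eq:stoch} with $h=v_\ell-A$. By \eqref{eq:flow} and the identity $\ell\partial_\ell v_\ell=-\dot G_\ell*f$,
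\begin{equation}\label{eq:rem}
\ell\partial_\ell R_\ell=H_\ell+DF_\ell(\dot G_\ell*R_\ell),\qquad
H_\ell=\sum_{k_1,k_2\leq\bar k<k_1+k_2}DF^{\alpha_1}_\ell(\dot G_\ell*F^{\alpha_2}_\ell),
\end{equation}
where all functionals are evaluated at $Z+v_\ell$. For admissible pairs, \eqref{eq:basic}, \eqref{eq:stoch} and $\bar k\delta\geq3$ give
\[
[H_\ell]_{w,\ell}\lesssim X_z^2\ell^{(\bar k+1)\delta+\theta-2}\lesssim X_z\ell^{\delta+\theta}.
\]

To bound the initial value $R_\eps$, view it as the local functional $F^\eps[\Phi]-F_\eps[\Phi-G_\eps*F^\eps[\Phi]]$ of $\Phi=Z+u$. In this expression, multiply each $F^\alpha$ and each $F^\alpha_\eps$ by $\nu^k$, with $\nu\in\mathbb C$. The result is entire in $\nu$, and it is $O(\nu^{\bar k+1})$ by \eqref{eq:eff}. By \eqref{eq:point} it is $O(\eps^{-2})$ for $|\nu|\leq\eps^{-\delta}$, also after a bounded complex perturbation of $\Phi$. The Schwarz lemma gives
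\begin{equation}\label{eq:Reps}
|R_\eps|\lesssim\eps^{(\bar k+1)\delta-2}\leq\eps^{\delta+\theta}.
\end{equation}
The Lipschitz constant of this functional in the supremum norm obeys the same bound.

\emph{Step 2: absorption.} Let $\cN$ be the supremum of $r_w^2[R_\ell]_{w,\ell}$ over admissible pairs. From $f=\cL(u-A)+m^2A-S$ and \eqref{eq:stoch} we get $[R_\ell]_{w,\ell}\lesssim\ell^{-2}$. Thus $\cN$ is finite, and the pairs with $\ell>r_w/2C_0$ contribute $O(1)$ to it.

Now let $\ell\leq r_w/2C_0$. For $w'\in B(w,(N+1)\ell)$ and $\eps\leq s\leq\ell$ we have $r_{w'}\geq r_w/2$, so $(w',s)$ is admissible. Integrating \eqref{eq:rem} from $\eps$ to $\ell$ and using \eqref{eq:basic}, we find
\begin{equation}\label{eq:absorb}
[R_\ell]_{w,\ell}\lesssim\eps^{\delta+\theta}+\int_\eps^\ell X_zs^{\delta+\theta}\big(1+\cN r_w^{-2}\big)\frac{ds}s
\lesssim X_z\ell^{\delta+\theta}(1+\cN)\,r_w^{-2}.
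\end{equation}
Therefore $\cN\lesssim1+c_0\cN$, and $\cN\lesssim1$ if $c_0$ is small. We take $w=z$ in \eqref{eq:absorb} and add the bound \eqref{eq:stoch} for $F_\ell[Z+v_\ell]$. This proves \eqref{eq:int1}.

\emph{Step 3: differences.} By \eqref{eq:int1} we may assume $\cD\leq1$, and then the same $A$ can be used for both solutions. For $\ell\leq\eps$ the claim follows from \eqref{eq:point} and Cauchy's estimate if $\eps'=\eps$, and from \eqref{eq:int1} if $\eps'<\eps$.

For admissible pairs, the identities $v_\ell-v'_\ell=K_\ell*(u-u')$ and $f-f'=\cL(u-u')$ give $\|v_\ell-v_\ell'\|_{w,\ell}\lesssim\cD$ and $[f-f']_{w,\ell}\lesssim\cD\ell^{-2}$. By \eqref{eq:stoch} and Cauchy's estimates, replacing $(\eps,v_\ell)$ by $(\eps',v'_\ell)$ changes $F^\alpha_\ell$ and $DF^\alpha_\ell$ by $O(\cD X_z\ell^{k\delta-2})$.

Define $\cN'$ as $\cN$, but for $R_\ell-R'_\ell$. The pairs with $\ell>r_w/4C_0$ contribute $O(\cD)$. For the other pairs and for $w'\in B(w,\ell)$ we have $[R_\eps-R'_\eps]_{w',\eps}\lesssim\cD X_z\eps^\delta r_w^{-2}$. If $\eps'=\eps$, this is the Lipschitz form of \eqref{eq:Reps}. If $\eps'<\eps$, it follows from \eqref{eq:absorb} for each solution separately. Subtracting the two equations \eqref{eq:rem} and integrating now gives
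\[
[R_\ell-R'_\ell]_{w,\ell}\lesssim X_z\ell^\delta(\cD+\cN')\,r_w^{-2}.
\]
Hence $\cN'\lesssim\cD$, and \eqref{eq:int2} follows as in Step 2.
\end{proof}

\section{Large scales}\label{sec:large}

We let the scale shrink near the initial time and at spatial infinity. Put
\[
r_M(z)=M^{-1}t^\sigma\wt^{-\eta/2},\qquad\sigma=\frac2{4-\delta},
\qquad\text{so that}\quad\sigma-\tfrac12\geq\tfrac\delta8,\quad1-\sigma(2-\delta)\geq\tfrac\delta4 .
\]
We always take $M\geq C_1X^{2/\delta}$ with $C_1$ large. Then $r_M\ll\min(1,\sqrt t)$, and $X_zr_M(z)^{\delta/2}\lesssim XM^{-\delta/2}$ is small. A solution is \emph{$M$-regular} on a time interval if it is flat on $B(z,r_M(z))$ for all $z$ with time in that interval. Theorem \ref{thm:interior} then applies at all these points.

\subsection{Integration}

\begin{lemma}\label{lem:schauder}
Let $0\leq b\leq\eta/2$, and let $\omega>0$ satisfy $\omega(x)\lesssim e^{2|x-x'|}\omega(x')$. Let $g$ be locally bounded and zero for $t\leq0$. Suppose that $[g]_{z,\ell}\leq t^{-b}\omega(x)\ell^{\delta-2}$ whenever $0<t\leq T$ and $\ell\leq c_0r_M(z)$. Then, for $0<t\leq T$,
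\begin{equation}\label{eq:sch1}
|G*g(z)|\lesssim t^{\delta/8-b}\,\omega(x)\big(M\wt^{\eta/2}\big)^{2-\delta}.
\end{equation}
If $b=0$ and $r=2r_M(z)$, then on $B(z,r)$ the function $G*g$ is within $C\omega(x)r^{\delta/2}$ of an affine function of $x$.
\end{lemma}

\begin{proof}
Let $c_0r_M(z)\leq\ell\leq1$. Cut a test function on $B(z,\ell)$ by a partition of unity of $\{t'>0\}$ whose cells at time $t'$ have size a small multiple of $r_M(t',x)$. The hypothesis applies to each piece. Since $b+\sigma(2-\delta)<1$, we obtain
\begin{equation}\label{eq:whitney}
[g]_{z,\ell}\lesssim\frac{\omega(x)}{\ell^2}\int_{(t-\ell^2)_+}^t(t')^{-b}\,r_M(t',x)^{\delta-2}dt'
\lesssim t^{-b}\omega(x)\,r_M(z)^{\delta-2}\min(1,t/\ell^2).
\end{equation}
Write $G=\int_0^1\dot G_\ell\dl+(G-G_1)$. On bounded time intervals, the last kernel and its derivatives are rapidly convergent sums of test functions of scale one. So it contributes in the same way as $\ell=1$. Since $|\dot G_\ell*g(z)|\lesssim\ell^2[g]_{z,\ell}$,
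\[
|G*g(z)|\lesssim t^{-b}\omega(x)\big(r_M^\delta+r_M^{\delta-2}\,t\,(1+|\log t|)\big),
\]
which implies \eqref{eq:sch1}.

For the second claim, the scales $\ell\leq r$ contribute $O(\omega r^\delta)$ on $B(z,r)$. By \eqref{eq:whitney}, the contribution of the other scales has first time derivative and second space derivatives of size $\omega r^{\delta-2}(1+|\log r|)$. Taylor's formula completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:apriori}}

Let $M_\star=C_1(X^{2/\delta}+\|u_0\|_\eta^{1/2})$, and let $M\geq M_\star$. Consider the statement
\begin{equation}\label{eq:PM}
[f]_{z,\ell}\leq C_2X_z\ell^{\delta-2}\qquad\text{for all }0<t\leq T,\ x\in\M,\ \ell\leq c_0r_M(z).
\end{equation}
With a suitable constant $C_2$, it holds if $u$ is $M$-regular, by Theorem \ref{thm:interior}. By \eqref{eq:point}, it also holds when $M$ is so large that $r_M\leq\eps$ everywhere.

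We show that \eqref{eq:PM} for $2M$ implies that $u$ is $M$-regular. We have $u=P_tu_0+G*g$ with $g=(f+S)\mathbf 1_{t>0}$. Apply Lemma \ref{lem:schauder} with $\omega(x)=CX_z$, and put $r=r_M(z)$. On $B(z,r)$, the function $G*g$ is within $CX_zr^{\delta/2}\lesssim XM^{-\delta/2}$ of an affine function. The same is true of $P_tu_0$, with error
\[
Cr^2t^{-1-\eta/2}\wt^\eta\|u_0\|_\eta\lesssim M^{-2}\|u_0\|_\eta .
\]
So $|u-A|\leq1$ on $B(z,r)$ for some $A\in\cA$, if $C_1$ is large. By \eqref{eq:sch1} we also have, on this box,
\[
|A|\leq1+|u|\lesssim\wt^\eta\big(t^{-\eta/2}\|u_0\|_\eta+XM^{2-\delta}\big).
\]
For large $C_1$ this gives $|A|\leq M^2t^{-2\sigma}\wt^\eta=r^{-2}$, as required.

By downward induction along $M=2^jM_\star$, the solution is $M_\star$-regular, and \eqref{eq:PM} holds for $M_\star$. Then \eqref{eq:sch1} gives $|u-P_tu_0|\lesssim XM_\star^{2-\delta}\wt^\eta$, which implies \eqref{eq:apriori}. \qed

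\subsection{Stability and proof of Theorem \ref{thm:flow}}

\begin{proposition}\label{prop:stab}
Under either assumption, let $u,u'$ be $M$-regular solutions on $(0,T']$, where $T'\leq T$, with cut-offs $\eps'\leq\eps$. For every $\Lambda\geq1$,
\[
\sup_{0<t\leq T'}\sup_x\;t^{\eta/2}e^{-|x|}|u-u'|\leq e^{C_M\sqrt\Lambda}\big(\|u_0-u_0'\|_\eta+\eps^\theta\mathbf 1_{\eps'\neq\eps}+e^{-\Lambda}\big).
\]
On the torus the bound holds with $\Lambda=1$, without the factor $e^{-|x|}$ and without the term $e^{-\Lambda}$.
\end{proposition}

\begin{proof}
Let $\cE$ be the supremum on the left, taken over $t\leq\tau$ only. It is finite because $f$ and $f'$ are bounded. Put $\cE'=\cE+\eps^\theta\mathbf 1_{\eps'\neq\eps}+e^{-\Lambda}$. Considering $|x|\leq\Lambda$ and $|x|>\Lambda$ separately, we see that the last factor in \eqref{eq:int2} satisfies
\[
\min(1,\cD)\lesssim t^{-\eta/2}e^{|x|}(\Lambda/\wt)^\eta\,\cE' .
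\]
Apply \eqref{eq:sch1} to $f-f'$. The total power of $\wt$ is $\eta\delta/4-\eta+\eta(2-\delta)/2<0$, so
\[
\cE\leq C\|u_0-u_0'\|_\eta+C_M\Lambda^\eta\tau^{\delta/8}\cE' .
\]
As $\eta\leq\delta/16$, the choice $\tau=c_M\Lambda^{-1/2}$ allows us to absorb $\cE$.

We repeat the argument from the times $\tau,2\tau,\dots$, now with $b=0$ and with the data measured by $\sup_xe^{-|x|}|u-u'|$. The solutions are $M$-regular with respect to these starting times too, since the required radii are smaller. Each of the $O(T/\tau)$ further steps costs a constant factor. On the torus the same proof works without weights.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flow}]
Work on the event that $X$ and $\sup_{|t|\leq T}\|Z(t)\|_\eta$ are finite for all integers $T$ and all rational $\eta$. Proposition \ref{prop:stoch} is uniform over $|t|\leq T$, so the preceding results hold for all starting times. Solutions with data in a ball of $\|\cdot\|_\eta$ are $M$-regular with a common $M$.

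Apply Proposition \ref{prop:stab} with $\eps'=\eps/2$ and $\Lambda=|\log\eps|$. The resulting bound is summable over dyadic $\eps$. This gives locally uniform convergence, uniformly on such balls. Taking instead $\eps'=\eps$ and $e^{-\Lambda}=\|u_0-u_0'\|_\eta$ gives equicontinuity in the data. By \eqref{eq:apriori} with $\eta/2$ in place of $\eta$, both statements also hold in the norm $\sup_x\wt^{-\eta}|\cdot|$ at each fixed time $t>s$. Since $\eta$ is arbitrary, they hold in $\cC$. The flow property of \eqref{eq:main} thus passes to the limit. The map $\phi_{t,s}$ depends only on the noise in $[s,t]$, so it defines a Feller Markov process.

Let $m>0$ and put $U_j=\sup_x\wt^{-\eta}|u(jT,x)|$ for $j\geq1$. Choose $T$ so large that $P_T$ has norm at most $1/2$ for this weight. Then \eqref{eq:apriori} and Young's inequality give $U_{j+1}\leq\frac34U_j+CX_j^{4/\delta}$, where each $X_j$ has the law of $X$. Together with \eqref{eq:apriori} at intermediate times, this proves the moment bounds. Balls for $\|\cdot\|_{\eta/2}$ are compact for $\|\cdot\|_\eta$, so the laws of $\phi_{t,0}(0)$ are tight on $\cC$. They are translation invariant, and the Krylov--Bogoliubov theorem gives the stationary measure.
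\end{proof}

\section{The gradient case}\label{sec:grad}

Assumption \ref{as:grad} holds throughout this section. The following bound takes the place of Theorem \ref{thm:apriori}.

\begin{proposition}[ultraviolet stability]\label{prop:uv}
For all $p,\eta>0$ we have $\sup_\eps\int\|\Phi\|^p_\eta\,d\mu^\eps<\infty$. Moreover, $\int\|\Phi\|^2_{H^{-1}}d\mu^\eps_L\lesssim L^2$ uniformly in $\eps$ and $L\geq2\pi$, where the norm is taken on the torus of side $L$.
\end{proposition}

\subsection{Proof of Theorem \ref{thm:grad}}

Let $\Omega_M$ be the event that $X\leq M$ and $\sup_{|t|\leq T}\|Z(t)\|_\eta\leq M$.

\emph{Step 1: short times.} Work on $\Omega_M$, let $\|u_0\|_\eta\leq2M$, and put $M_1=C_1M^{2/\delta}$. The oscillation of $P_tu_0$ on $B(z,r_{M_1}(z))$ is at most $Cr_{M_1}t^{-(1+\eta)/2}M\leq1$. So $u$ is $M_1$-regular, with the constants $A=P_tu_0(x)$, for as long as $\sup_x|u-P_tu_0|\leq1$. During this time, Theorem \ref{thm:interior} and \eqref{eq:sch1} give $|u-P_tu_0|\lesssim MM_1^2t^{\delta/8}$. By continuity in time, $u$ is $M_1$-regular and $\|u(t)\|_\eta\lesssim M$ up to a time $\tau=cM^{-C}\leq1$.

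The same holds for other starting times. Consequently, if $\|u(j\tau/2)\|_\eta\leq2M$ for all $0\leq j\leq2T/\tau$, then $\sup_{t\leq T}\|u(t)\|_\eta\lesssim M$. In that case $u$ is also $M_2$-regular on $(0,T]$, with $M_2$ depending only on $M$ and $T$.

\emph{Step 2: equilibrium.} Let $\Phi_0$ have law $\mu^\eps$ and be independent of $\zeta$. Then every $\Phi^\eps(t)$ has law $\mu^\eps$. Step 1, Proposition \ref{prop:uv} and a union bound give
\begin{equation}\label{eq:stat}
\P\Big(\sup_{t\leq T}\|\Phi^\eps(t)\|_\eta>CM\Big)\leq\P(\Omega_M^c)+C_p\tau^{-1}M^{-p}.
\end{equation}
For large $p$ the right hand side tends to zero as $M\to\infty$, uniformly in $\eps$.

\emph{Step 3: changing the initial condition.} Fix $\eps$, and let $\Psi^0,\Psi^1$ solve \eqref{eq:main} with deterministic data of norm at most $M$. We claim that for every measurable $\Theta$ with values in $[0,1]$ that depends only on the path after time $\tau$,
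\begin{equation}\label{eq:harnack}
\E\Theta(\Psi^1)\leq\P(\Omega_M^c)+C_M\big(\E\Theta(\Psi^0)\big)^{1/2}.
\end{equation}
Let $\Psi^s$ be the solution with data $(1-s)\Psi^0(0)+s\Psi^1(0)$. It is continuously differentiable in $s$. By Step 1 and Proposition \ref{prop:stab}, we have $|\partial_s\Psi^s(t,x)|\leq C_Mt^{-\eta/2}$ on $\Omega_M$ for $t\leq\tau$.

The process $t\mapsto\Psi^{\min(t/\tau,1)}(t)$ starts at $\Psi^0(0)$ and equals $\Psi^1$ after time $\tau$. It solves \eqref{eq:main} with the additional adapted forcing
\[
h(t)=\tau^{-1}\mathbf 1_{t<\tau}\,\partial_s\Psi^s(t)\big|_{s=t/\tau}.
\]
On $\Omega_M$ we have $\int\|h(t)\|_{L^2}^2dt<C'_M$. Switch $h$ off when this integral reaches $C_M'$, and let $\tilde\Psi$ be the solution with the resulting forcing. Girsanov's theorem and the Cauchy--Schwarz inequality give $\E\Theta(\tilde\Psi)\leq C_M(\E\Theta(\Psi^0))^{1/2}$. Since $\Theta(\tilde\Psi)=\Theta(\Psi^1)$ on $\Omega_M$, this proves \eqref{eq:harnack}.

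\emph{Step 4: convergence.} Let $\Theta$ be the indicator of $\{\sup_{\tau\leq t\leq T}\|\Phi(t)\|_\eta>M'\}$. Average \eqref{eq:harnack} over $\Psi^0(0)$ with respect to $\mu^\eps$, restricted to the ball of radius $M$. This ball has mass at least $1/2$ for large $M$. Use \eqref{eq:stat} to let $M'\to\infty$, then let $M\to\infty$, and use Step 1 on $[0,\tau]$. For every $M_0$ we obtain
\[
\lim_{M'\to\infty}\ \sup_\eps\ \sup_{\|\Phi_0\|_\eta\leq M_0}\P\Big(\sup_{t\leq T}\|\Phi^\eps(t)\|_\eta>M'\Big)=0 .
\]
By Step 1, the probability that $u$ is not $M_2$-regular on $(0,T]$ tends to zero as $M_2\to\infty$, with the same uniformity. Proposition \ref{prop:stab} now shows that $\Phi^\eps-Z$ is Cauchy in probability, and equicontinuous in probability with respect to $\Phi_0$. Both statements are uniform on balls of $\|\cdot\|_\eta$. So the transition operators, applied to bounded Lipschitz functions, converge uniformly on these balls to continuous limits. Together with the last display, this allows the Markov property to pass to the limit, and proves (i).

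\emph{Step 5: the invariant measure.} By Proposition \ref{prop:uv} the measures $\mu^\eps$ are tight on $\cC$. By Step 4 every limit point is invariant. Inequality \eqref{eq:harnack} passes to the limit for continuous functions of $\Phi(1)$, and it extends to Borel functions by approximation. Letting $M\to\infty$, we see that the laws of $\Phi(1)$ for any two initial conditions have the same null sets.

Doob's theorem states that a Markov chain with mutually equivalent transition probabilities and an invariant probability measure converges to that measure in total variation from every starting point \cite{KS15}. We apply it at integer times, and note that the distance to an invariant measure is non-increasing in $t$. In particular the invariant measure is unique, so $\mu^\eps$ converges. This proves (ii).

Finally, by translation invariance, the second bound of Proposition \ref{prop:uv} says that $(1-\Delta)^{-1/2}\Phi$ has a uniformly bounded second moment at each point under $\mu^\eps_L$. This implies (iii). \qed

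\subsection{Proof of Proposition \ref{prop:uv}}\label{sec:uv}

We use the finite range decomposition of \cite{Bau13}. Take an even Schwartz function $\varpi\geq0$ with Fourier transform supported in $[-1,1]$ and with $\int_0^\infty s\varpi(s)ds=1$. Put $\dot C_\ell=\ell^2\varpi(\ell\sqrt{m^2-\Delta})$, so that $(m^2-\Delta)^{-1}=\int_0^\infty\dot C_\ell\dl$. By finite propagation speed, the kernel of $\dot C_\ell$ has range $\ell$. It satisfies $|\partial^\beta\dot C_\ell|\lesssim\ell^{-|\beta|}$ for $\ell\leq1$.

Let $Y_\ell$ be the Gaussian field with covariance $\int_\ell^\infty\dot C_s\frac{ds}s$ and with independent increments as $\ell$ decreases. Then $Y_0$ has law $\mu^0$. Write $\E_{\ell,r}g(\varphi)=\E g(\varphi+Y_\ell-Y_r)$. Define densities by $V^\alpha_0[\varphi](x)=\lambda^\eps_\alpha W^\eps_Q[\varphi](x)$ and
\begin{equation}\label{eq:pol}
V^\alpha_r=\E_{0,r}V^\alpha_0+\int_0^r\E_{\ell,r}\,b^\alpha_\ell\,\dl,\qquad
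b^\alpha_\ell(x)=-\frac12\sum_{\alpha_1+\alpha_2=\alpha}\int\big\langle DV^{\alpha_1}_\ell(x),\dot C_\ell DV^{\alpha_2}_\ell(x')\big\rangle dx' .
\end{equation}
This is the Polchinski equation in integral form. Thus $\sum_\alpha\ft^\alpha\int V^\alpha_r=-\log\E_{0,r}e^{-\cV^\eps_\ft}$ as formal series. Each $V^\alpha_r$ is a local functional of time-independent fields, at scale $r\vee\eps$ and with charge $Q$. The next result is proved in Appendix \ref{app:static}.

\begin{proposition}\label{prop:static}
For $k\leq\bar k$ we have $|\lambda^\eps_\alpha|\lesssim\eps^{y-y_Q-}$. For real constants $c$ and real fields $\varphi$,
\begin{align}
|V^\alpha_\ell[c+h](x)|&\lesssim\ell^{y-2-}e^{N\|h\|_{x,\ell}}&&\text{if }\eps\leq\ell\leq1,\label{eq:V1}\\
|V^\alpha_\ell[\varphi+h](x)|&\lesssim\eps^{y-2-}\exp\Big(C\sup_{|x'-x|\leq C\eps}|\rho_\eps*h(x')|\Big)&&\text{if }\ell\leq\eps.\label{eq:V2}
\end{align}
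\end{proposition}

Fix a small $\ell_0$. Because the range is finite, the densities $V^\alpha_\ell$ with $\ell,\eps\leq\ell_0$ are the same on all tori of side $L\geq2\pi$. We work on such a torus, with constants independent of $L$.

We claim that on some probability space there are a free field $\tilde Y_0$ and a random function $I_0$ with $|I_0|\lesssim1$ such that, for all $\Theta\geq0$,
\begin{equation}\label{eq:uv}
\int\Theta\,d\mu^\eps_L\leq e^{CL^2}\big(\tilde\E\,\Theta(\tilde Y_0-I_0)^2\big)^{1/2}.
\end{equation}
The first bound of Proposition \ref{prop:uv} follows at once. The second follows from the choice $\Theta=\exp(c\|\Phi\|^2_{H^{-1}})$ with small $c$ and from Jensen's inequality. If $\eps\geq\ell_0$, then $|\cV^\eps|\lesssim L^2$ and \eqref{eq:uv} is clear. So let $\eps<\ell_0$.

\emph{Step 1: a cut-off potential.} Put $\Lambda_\ell=|\log\ell|^{3/4}$ and
\[
n_\ell[\varphi](x)^2=\sum_{1\leq|\beta|\leq N+2}\ell^{2|\beta|-2}\int_{\R^2}\frac{|\partial^\beta\varphi(x')|^2}{(1+|x-x'|^2/\ell^2)^3}dx' .
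\]
Then $|\ell\partial_\ell n_\ell^2|\lesssim n_\ell^2$, and Sobolev's inequality gives $\|\varphi-\varphi(x)\|_{x,\ell}\lesssim n_\ell[\varphi](x)$. Take a smooth $\chi_1$ equal to one on $[0,1]$ and to zero on $[2,\infty)$. With $V_\ell=\sum_{k\leq\bar k}V^\alpha_\ell$, set $U_\ell=\int V_\ell\,dx$ for $\ell\leq\eps$, and $U_\ell=\int\chi_1(n_\ell^2/\Lambda_\ell^2)V_\ell\,dx$ for $\eps<\ell\leq\ell_0$. Thus $U_0=\cV^\eps$. The defect in the Polchinski equation is
\[
\mathcal H_\ell=\ell\partial_\ell U_\ell-\tfrac12\operatorname{Tr}(\dot C_\ell D^2U_\ell)+\tfrac12\langle DU_\ell,\dot C_\ell DU_\ell\rangle .
\]

Let $\ell>\eps$. Since $e^{C\Lambda_\ell}\lesssim\ell^{0-}$, the bound \eqref{eq:V1} shows that $V^\alpha_\ell(x)$ and its derivatives in $\varphi$ are $O(\ell^{k\delta-2})$ wherever $n_\ell(x)\lesssim\Lambda_\ell$. So the cut-off density, its derivative $\ell\partial_\ell$ and its trace term are $O(\ell^{\delta-2})$. Its derivative in the direction of a bump of height one and width $\ell$ at $x'$ is $O(\ell^{\delta-2}(1+|x-x'|/\ell)^{-3})$. It follows that
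\begin{equation}\label{eq:drift}
|\partial^\beta\dot C_\ell DU_\ell|\lesssim\ell^{\delta-|\beta|}.
\end{equation}
It also follows that the last term of $\mathcal H_\ell$ is a double integral over the base points $(x,x')$ of two densities, whose integrand has $L^1$ norm $O(\ell^{2\delta-2})$ in either variable.

Where $n_\ell(x)$ and $n_\ell(x')$ are less than $\Lambda_\ell$, the integrands in $\mathcal H_\ell$ agree with those without cut-off. Without cut-off, \eqref{eq:pol} cancels all terms at $x$ except those with $k_1+k_2>\bar k$, which are $O(\ell^{(\bar k+1)\delta-2})$. Moreover, in that case only points with $|x-x'|\lesssim\ell$ occur. For these $n_\ell(x')\lesssim n_\ell(x)$, so the bounds above still apply to them when $n_\ell(x)<\Lambda_\ell$. Altogether,
\begin{equation}\label{eq:defect}
|\mathcal H_\ell[\varphi]|\lesssim\ell^\delta L^2+\ell^{\delta-2}\,\big|\{x:n_\ell[\varphi](x)\geq\Lambda_\ell\}\big| .
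\end{equation}
The jump of $U_\ell$ at $\ell=\eps$ obeys the same bound. For $\ell\leq\eps$, \eqref{eq:V2} gives $|\mathcal H_\ell|\lesssim(\ell/\eps)^2\eps^\delta L^2$ and $|\dot C_\ell DU_\ell|\lesssim\ell^2\eps^{\delta-2}\leq\ell^\delta$.

\emph{Step 2: change of measure.} Apply It\^o's formula to $U_\ell[Y_\ell]$ as $\ell$ decreases from $\ell_0$ to zero. The martingale part $\cM$ has bounded quadratic variation for fixed $\eps$, and
\[
e^{-\cV^\eps[Y_0]}=e^{-\cM-\frac12\langle\cM\rangle}\,e^{\Xi},\qquad
\Xi=-U_{\ell_0}[Y_{\ell_0}]+(U_{\eps+}-U_\eps)[Y_\eps]+\int_0^{\ell_0}\mathcal H_\ell[Y_\ell]\,\dl .
\]
Let $\tilde\P$ have density $e^{-\cM-\frac12\langle\cM\rangle}$. By Girsanov's theorem, $Y_\ell=\tilde Y_\ell-I_\ell$, where $\tilde Y$ has under $\tilde\P$ the original law of $Y$, and $I_\ell=\int_\ell^{\ell_0}\dot C_sDU_s[Y_s]\frac{ds}s$. Step 1 gives $|I_0|\lesssim1$, and \eqref{eq:drift} gives $n_\ell[I_\ell]\lesssim1$ for $\ell\geq\eps$. If $\ell_0$ is small, $n_\ell[Y_\ell]\geq\Lambda_\ell$ therefore implies $n_\ell[\tilde Y_\ell]\geq1+\Lambda_\ell/2$. By \eqref{eq:defect},
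\begin{equation}\label{eq:Xi}
|\Xi|\leq C_{\ell_0}L^2+C\eps^\delta\Gamma_\eps^2+C\int_\eps^{\ell_0}\ell^\delta\,\Gamma_\ell^2\,\dl,\qquad
\Gamma_\ell^2=\ell^{-2}\int\big(n_\ell[\tilde Y_\ell](x)-\Lambda_\ell/2\big)_+^2dx,
\end{equation}
where $C$ does not depend on $\ell_0$.

\emph{Step 3: concentration.} The variables $n_\ell[\tilde Y_\ell](x)$ have uniform Gaussian tails. Hence $\tilde\E\Gamma_\ell^2\lesssim L^2\ell^{-2}e^{-c\Lambda_\ell^2}\lesssim L^2$. Shifting $\tilde Y_\ell$ by $h$ changes $\Gamma_\ell$ by at most
\[
\ell^{-1}\|n_\ell[h]\|_{L^2}\lesssim\sum_{1\leq|\beta|\leq N+2}\ell^{|\beta|-1}\|\partial^\beta h\|_{L^2}.
\]
The covariance of $\tilde Y_\ell$ has symbol $O(|\xi|^{-2}(1+\ell|\xi|)^{-2N-2})$, so this is bounded by a constant times the Cameron--Martin norm of $h$. Gaussian concentration gives $\tilde\E e^{c\Gamma_\ell^2}\leq e^{CL^2}$, uniformly in $\ell$.

The weights of the $\Gamma_\ell^2$ in \eqref{eq:Xi} have total mass $O(\ell_0^\delta)$. For small $\ell_0$, Jensen's inequality therefore gives $\tilde\E e^{2|\Xi|}\leq e^{CL^2}$, and hence also $\tilde\E e^\Xi\geq e^{-CL^2}$. Since $\int\Theta\,d\mu^\eps_L=\tilde\E[\Theta(Y_0)e^\Xi]/\tilde\E e^\Xi$, the Cauchy--Schwarz inequality proves \eqref{eq:uv}. \qed

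\appendix

\section{Stochastic estimates}\label{app:stoch}

In this appendix $N$ may increase from one statement to the next, finitely many times. We write $\cF=O_\ell(\mathsf b)$ if, for some $N$ and every $p<\infty$, the $L^p(\P)$ norm of $\tn{\cF}_{z,\ell,A}$ is at most $C_p\mathsf b$. The bound is to be uniform in $z$, in all $A\in\cA$, and in $\eps$ and the scales.

Increasing $N$ decreases $\tn{\cdot}$. A smooth function on a box extends to $\R^3$ with control of any given number of derivatives. So, after increasing $N$, we may bound the norm of a local functional on one box by its norms on finitely many boxes of comparable size whose interiors cover it.

\subsection{Averaging}

\begin{lemma}\label{lem:mean}
Let $A$ be real and affine, and let $\ell\leq s$. Let $g$ be an entire function of the field, with charge $Q$ and with $|g(A+h)|\leq e^{N\|h\|_{w,\ell}}$ for all smooth complex $h$.
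\begin{enumerate}
\item[(a)] Let $Y$ be a smooth centred stationary Gaussian field with covariance $\mathsf c\,\mathrm{Id}$. Suppose that $\mathsf c$ is even in $x$ and that $|\partial^\beta\mathsf c|\lesssim s^{-|\beta|}$ for $\beta\neq0$. Then
\[
e^{|Q|^2\mathsf c(0)/2}\,\E g(A+h+Y)=g(A+h)+O\big((\ell/s)^2e^{N\|h\|_{w,\ell}}\big).
\]
\item[(b)] Suppose that $Dg(A)$ annihilates the affine functions of $x$ that vanish at $w$. Then
\[
g(A+h)=e^{iQ\cdot h(w)}g(A)+O\big((\ell/s)^2e^{C\|h\|_{w,s}}\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), we extract the factor $e^{iQ\cdot Y(w)}$ and use the Cameron--Martin formula, continued analytically to imaginary shifts. The left hand side becomes $\E g(A+h+Y')$, where
\[
Y'=Y-Y(w)+iQ\big(\mathsf c(\cdot-w)-\mathsf c(0)\big).
\]
The variable $(s/\ell)\|Y'\|_{w,\ell}$ has uniform Gaussian tails. Also $\|\E Y'\|_{w,\ell}\lesssim(\ell/s)^2$, because $\nabla_x\mathsf c(0)=0$. Taylor's formula and Cauchy's estimates give the claim.

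For (b), put $h_1=h-h(w)$, so that $\|h_1\|_{w,\ell}\lesssim(\ell/s)\|h\|_{w,s}$. After subtraction of its linear part in $x$, the norm of $h_1$ is $O((\ell/s)^2\|h\|_{w,s})$. Now expand $g(A+h)=e^{iQ\cdot h(w)}g(A+h_1)$ to first order in $h_1$.
\end{proof}

\begin{lemma}\label{lem:sup}
Let $\cF$ be a local functional at scale $r$. Suppose that for all $p$,
\[
\|\langle\cF[Z+A+h],\psi\rangle\|_{L^p}\lesssim\mathsf b\,e^{N\|h\|_{*,r}}\,r^4\|\psi\|_{*,r},
\]
for all deterministic $A\in\cA$, $h$ and $\psi$, where $\psi$ is supported in a box of size $O(r)$. Then $\cF=O_r(\mathsf b)$.
\end{lemma}

\begin{proof}
Rescale to $r=1$, and write $\|\cdot\|'$ for the norms with a larger integer $N'$. Extend $h$ periodically from the box on which the functional depends, and expand it in a Fourier series. If $N'$ is large, we get $h=\sum_jc_je_j$ on that box. Here the $e_j$ are fixed multiples of Fourier modes with $\sum_j\|e_j\|_{*,1}\leq1$, and $|c_j|\leq C\|h\|'_{z,1}$. In the same way $\psi=\sum_ic'_i\psi_i$, with fixed, compactly supported $\psi_i$, where $\sum_i\|\psi_i\|_{*,1}\leq1$ and $|c'_i|\leq C\|\psi\|'_{*,1}$. Put
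\[
T_l=\sum_{i,j_1,\dots,j_l}\big|\langle D^l\cF[Z+A](e_{j_1},\dots,e_{j_l}),\psi_i\rangle\big| .
\]
Cauchy's formula on the polydisc with radii $1/(N\|e_j\|_{*,1})$ gives $\|T_l\|_{L^p}\lesssim\mathsf b\,(eN)^l$. Summing the Taylor series, we find for $\|\psi\|'_{*,1}\leq1$ that
\[
|\langle\cF[Z+A+h],\psi\rangle|\lesssim\sum_l\frac{(C\|h\|'_{z,1})^l}{l!}T_l\leq e^{2eNC\|h\|'_{z,1}}\sum_l(2eN)^{-l}T_l .
\]
The last sum depends neither on $h$ nor on $\psi$, and its $L^p$ norm is $O(\mathsf b)$.
\end{proof}

We call $\cF$ \emph{centred} if, for each $z$, the function $A'\mapsto\E\cF[Z+A'](z)$ on the space of all real affine functions vanishes together with its derivative at every $A\in\cA$.

\begin{lemma}[averaging]\label{lem:av}
Let $\cF=O_\ell(1)$ be a local functional at scale $\ell$ with charge $Q$. Then $|\E\cF[Z]|\lesssim\ell^{d_Q}$. Let $0\leq\gamma<2$, and suppose that $\gamma\leq d_Q$ or that $\cF$ is centred. Then $\cF=O_r((\ell/r)^\gamma)$ for $\ell\leq r\leq1$.
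\end{lemma}

\begin{proof}
We verify the hypothesis of Lemma \ref{lem:sup}, with $r^4\|\psi\|_{*,r}\leq1$. Let $J_w(\Phi)$ be the average of $\cF[\Phi]$ against a fixed bump function, even in $x$ and of integral one, rescaled to $B(w,\ell)$. Smoothing $\psi$ with this bump changes it by $(\ell/r)^2$ times a test function of scale $r$. By the averaged form of \eqref{eq:basic}, it is therefore enough to estimate
\[
\cM=\int\psi(w)\,J_w(Z+A+h)\,dw .
\]

\emph{Step 1: decomposition of $Z$.} Take a cut-off $\hat\chi(\tau,\xi)$, even in each variable, equal to one for $\tau^2+|\xi|^4\leq1$ and to zero for $\tau^2+|\xi|^4\geq2$. Choose it so that $\hat\chi^{1/2}$ and $(1-\hat\chi)^{1/2}$ are smooth, and put $\hat\chi_s=\hat\chi(s^2\tau,s\xi)$. Let $s$ range over $\ell,2\ell,\dots,s_*$, where $r/2<s_*\leq r$. Multiplying the spectral density of $Z$ by $1-\hat\chi_\ell$, by $\hat\chi_s-\hat\chi_{2s}=\hat\chi_s(1-\hat\chi_{2s})$ and by $\hat\chi_{s_*}$, we realise $Z$ as an independent sum
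\[
Z=Z_{<\ell}+\sum_{s<s_*}Z_s+Z_{\geq s_*}.
\]
Write $Z=Z_{<s}+Z_{\geq s}$ accordingly. The field $Z_{\geq s}$ satisfies the hypotheses of Lemma \ref{lem:mean}(a), with $\mathsf c(0)=\frac1{2\pi}\log\frac1s+O(1)$. Thus $e^{|Q|^2\mathsf c(0)/2}\asymp s^{-d_Q}$.

Each $Z_s$ is the convolution of a white noise with a kernel whose derivatives are bounded by $C_\beta s^{-2-|\beta|}(1+|z|/s)^{-10}$, where $|z|$ is the parabolic norm. The same is true of $Z_{<\ell}$, with $s=\ell$, in the region $|z|\geq\ell$. Both facts follow by integration by parts in frequency.

\emph{Step 2: conditional means.} Put $g_{s,w}(\varphi)=\E J_w(Z_{<s}+\varphi)$ and $g_w(\varphi)=\E J_w(Z+\varphi)$. Adding a real constant to the field does not change $|J_w|$, and $\|Z_{\geq s}-Z_{\geq s}(w)\|_{w,s}$ has uniform Gaussian tails. So the hypothesis gives $|g_{s,w}(A+h)|\lesssim e^{N\|h\|_{w,\ell}}$. By Lemma \ref{lem:mean}(a) with $Y=Z_{\geq s}$,
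\[
g_{s,w}(A+h)=e^{|Q|^2\mathsf c(0)/2}g_w(A+h)+O\big((\ell/s)^2e^{N\|h\|_{w,\ell}}\big).
\]
The case $s=\ell$ shows that $|g_w(A+h)|\lesssim\ell^{d_Q}e^{N\|h\|_{w,\ell}}$. By stationarity, this contains the first claim of the lemma. If $\cF$ is centred, Lemma \ref{lem:mean}(b) improves this bound to $\ell^{d_Q}(\ell/s)^2e^{C\|h\|_{w,s}}$. In both cases,
\begin{equation}\label{eq:cond}
|g_{s,w}(A+h)|\lesssim(\ell/s)^\gamma e^{C\|h\|_{w,s}}.
\end{equation}

\emph{Step 3: fluctuations.} Let $\cM_s=\int\psi(w)g_{s,w}(A+h+Z_{\geq s})\,dw$. We suppress the factor $e^{C\|h\|_{*,r}}$ in what follows. By \eqref{eq:cond}, $\|\cM_{s_*}\|_{L^p}\lesssim(\ell/r)^\gamma$.

The variable $\cM_{2s}$ is the average of $\cM_s$ over the white noise that generates $Z_s$. Tile $\R\times\M$ by parabolic cells $P$ of size comparable to $s$. Let $\cM_s^P$ be the result of resampling this noise in $P$. For $p\geq2$, the inequalities of Burkholder and Minkowski give
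\[
\|\cM_s-\cM_{2s}\|_{L^p}^2\lesssim\sum_P\|\cM_s-\cM_s^P\|_{L^p}^2 .
\]
If $w$ is within distance $Cs$ of $P$, we bound the two integrands separately by \eqref{eq:cond}. Otherwise, resampling changes the field by a Gaussian field of size $(\operatorname{dist}(w,P)/s)^{-5}$ in the norm $\|\cdot\|_{w,s}$, and we use \eqref{eq:cond} with Cauchy's estimate. Thus
\[
\|\cM_s-\cM_s^P\|_{L^p}\lesssim(\ell/s)^\gamma\int|\psi(w)|\,\big(1+\operatorname{dist}(w,P)/s\big)^{-5}dw .
\]
Each of these integrals is $O((s/r)^4)$, and their sum over $P$ is $O(1)$. Hence $\|\cM_s-\cM_{2s}\|_{L^p}\lesssim(\ell/s)^\gamma(s/r)^2$.

The same argument applies to $Z_{<\ell}$, with the hypothesis $\cF=O_\ell(1)$ in place of \eqref{eq:cond}. It gives $\|\cM-\cM_\ell\|_{L^p}\lesssim(\ell/r)^2$. As $\gamma<2$, the sum of all these bounds is $O((\ell/r)^\gamma)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:static}}\label{app:static}

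We use induction on $k$. The hypothesis for lower orders and Cauchy's estimates show that $b^\alpha_\ell$ satisfies \eqref{eq:V1} for $\ell\geq\eps$. Here the integral over $x'$ contributes a factor $\ell^2$. For $\ell\leq\eps$, the functional $b^\alpha_\ell$ satisfies \eqref{eq:V2} with an extra factor $(\ell/\eps)^2$, because $|\rho_\eps*\dot C_\ell*\rho_\eps|\lesssim(\ell/\eps)^2$. In particular, for $r\leq\eps$ the integral term in \eqref{eq:pol} satisfies \eqref{eq:V2}.

Put $\mathsf m_r=\E V^\alpha_r[Y_r](x)$. Then $\mathsf m_r=\lambda^\eps_\alpha+\int_0^r\E b^\alpha_\ell[Y_\ell](x)\dl$. Lemma \ref{lem:mean}(a) with $s=\ell$ gives
\[
|\E b^\alpha_\ell[Y_\ell](x)|\lesssim\ell^{y-y_Q-}\quad\text{for }\eps\leq\ell\leq1,\qquad|\mathsf m_\eps-\lambda^\eps_\alpha|\lesssim\eps^{y-y_Q-}.
\]
We claim that $|\mathsf m_r|\lesssim r^{y-y_Q-}$ for $\eps\leq r\leq1$. There are three cases.
\begin{itemize}
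\item If $\alpha$ is elementary, then $\mathsf m_r=\lambda_q$.
\item If $k\geq2$ and $y>y_Q$, then $\lambda^\eps_\alpha=0$, and we integrate upwards from $\eps$.
\item If $\alpha$ is divergent, then \eqref{eq:norm} expresses $\mathsf m_1$ through joint cumulants of the variables $\int V^{\alpha'}_1[Y_1]$ of lower order. These have bounded moments, so $|\mathsf m_1|\lesssim1$. We then integrate downwards from one.
\end{itemize}
The claim at $r=\eps$ gives the bound on $\lambda^\eps_\alpha$. Since $|W^\eps_Q|\lesssim\eps^{-d_Q}$ on real fields, \eqref{eq:V2} follows.

For $r\geq\eps$ write $V^\alpha_r=\E_{\eps,r}V^\alpha_\eps+\int_\eps^r\E_{\ell,r}b^\alpha_\ell\dl$. Let $g$ denote $b^\alpha_\ell(x)$, or $V^\alpha_\eps(x)$ with $\ell=\eps$. Apply Lemma \ref{lem:mean}(a) to $\E_{\ell,r}g$ and to the field $Y_r$, whose covariance we call $\mathsf c_r$. Then apply Lemma \ref{lem:mean}(b) to $\varphi\mapsto\E g(\varphi+Y_\ell)$. This function has size $\ell^{y-y_Q-}$, and it satisfies the hypothesis of (b) because it is invariant under reflection about $x$. We obtain
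\[
\E_{\ell,r}g(h)=e^{|Q|^2\mathsf c_r(0)/2+iQ\cdot h(x)}\,\E g(Y_\ell)+O\big(\ell^{y-2-}(\ell/r)^2e^{C\|h\|_{x,r}}\big).
\]
Since $y>0$, integration over $\ell$ gives $|V^\alpha_r[h](x)|\lesssim(r^{-d_Q}|\mathsf m_r|+r^{y-2-})e^{C\|h\|_{x,r}}$. This proves \eqref{eq:V1}. \qed

\subsection{Proof of Proposition \ref{prop:stoch}}

Under either assumption we have $|a^\eps_\alpha|\lesssim\eps^{y-y_Q-}$. Since $\|G_\ell\|_{L^1}\lesssim\ell^2$, induction in \eqref{eq:eff} proves \eqref{eq:point} for all $\ell\leq2\eps$, with the better factor $\eps^{y-2-}$.

In the gradient case $G$ is integrable, and we define $F^\alpha_\infty$ by \eqref{eq:eff} with $G$ in place of $G_\ell$. The next lemma transfers the normalisation \eqref{eq:norm} to the dynamics.

\begin{lemma}\label{lem:ward}
In the gradient case, $\E F^\alpha_\infty[Z]=0$ for every divergent $\alpha$.
\end{lemma}

\begin{proof}
Fix $\eps$ and substitute $\ft^\alpha=\nu^ke^{iQ\cdot c+sy}$, with $c\in\R^n$ and $s\in\R$. For small complex $\nu$, the equation $f=\sum_\alpha\ft^\alpha F^\alpha[Z+G*f]$ is solved by a contraction in $L^\infty$. Its solution is analytic in $\nu$, with Taylor series $\sum_\alpha\ft^\alpha F^\alpha_\infty[Z]$.

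For real $\nu$, the process $Z+G*f$ is a stationary adapted solution of the Langevin equation for $\cV^\eps_\ft$. If $\nu$ is small, that equation contracts differences of solutions in $L^2$. So its only invariant measure is its Gibbs measure. The spatial integral of its non-linearity is $-\nabla_c\cV^\eps_\ft$, and therefore
\[
|\T^2|\,\E f=\nabla_c\log\int e^{-\cV^\eps_\ft}d\mu^0 .
\]
The functions $\nu^ke^{iQ\cdot c+sy}$ are linearly independent. Comparing coefficients and using \eqref{eq:norm} completes the proof.
\end{proof}

Choose $0<\theta<\delta/2$ so small that $y-2\theta>y_Q$ for all types with $k\leq\bar k$ and $y>y_Q$. We prove by induction on $k\leq\bar k$ that, for $\eps\leq r\leq1$,
\begin{equation}\label{eq:ind}
F^{\alpha,\eps}_r=O_r(r^{y-2-}),\qquad F^{\alpha,\eps}_r-F^{\alpha,\eps/2}_r=O_r(\eps^{2\theta}r^{y-2\theta-2-}).
\end{equation}

\emph{Elementary types.} We have $W^\eps_Q=O_\eps(\eps^{-d_Q})$, so Lemma \ref{lem:av} gives
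\begin{equation}\label{eq:W}
W^\eps_Q=O_r(r^{-d_Q})\qquad\text{whenever }d_Q<2 .
\end{equation}
Since $\E W^\eps_q[Z+A']=e^{iq\cdot A'}$ for every affine $A'$, the difference $W^\eps_q-W^{\eps/2}_q$ is centred. We apply Lemma \ref{lem:av} to it with $\gamma=d_q+2\theta<2$. The outer mollifiers can be moved onto the test function, where their difference gains a factor $\eps/r$. This proves \eqref{eq:ind} for $k=1$.

\emph{The inductive step.} Let $k\geq2$. By \eqref{eq:flow},
\begin{equation}\label{eq:duh}
F^\alpha_r=F^\alpha_\eps+\int_\eps^rB^\alpha_\ell\,\dl .
\end{equation}
The pointwise bound gives $F^\alpha_\eps=O_\eps(\eps^{y-2-})$. The induction hypothesis, \eqref{eq:basic}, Cauchy's estimate and H\"older's inequality give $B^\alpha_\ell=O_\ell(\ell^{y-2-})$.

Now consider $\eps^{-2\theta}$ times the difference of the functionals with cut-offs $\eps$ and $\eps/2$. It satisfies \eqref{eq:duh} and the same two bounds, with $y-2\theta$ in place of $y$. It also has the same charge and symmetries. So each of the following three arguments proves both parts of \eqref{eq:ind}.

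\emph{Case 1: $\alpha$ is not divergent.} Choose $\gamma<2$ with $\gamma\leq d_Q$ and $y-2\theta+\gamma>2$. Apply Lemma \ref{lem:av} to each term of \eqref{eq:duh}. The integral $\int_\eps^r\ell^{y-2-}(\ell/r)^\gamma\dl$ is $O(r^{y-2-})$, and so is the initial term.

\emph{Case 2: $\alpha$ is divergent, in the odd case.} Then $Q=0$. Let $\iota$ be the spatial reflection about a point $x$. The relation $a_{-q}=-a_q$ and induction give
\[
F^{(k,Q,y)}_\ell[-\Phi\circ\iota]=-F^{(k,-Q,y)}_\ell[\Phi]\circ\iota
\]
for all types, and likewise for $B_\ell$. Let $A\in\cA$. Since $Q=0$, we may assume that $A(x)=0$. Then $-(Z+A)\circ\iota$ has the same law as $Z+A$. So every term of \eqref{eq:duh} has mean zero at $(t,x)$, for every affine $A$. These terms are thus centred, and we argue as in Case 1 with $\gamma$ close to $2$.

\emph{Case 3: $\alpha$ is divergent, in the gradient case.} Uniqueness in \eqref{eq:eff} gives the following identity for the full formal series:
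\[
F_\infty[Z]=F_1\big[Z+(G-G_1)*F_\infty[Z]\big].
\]
Thus $F^\alpha_\infty[Z]-F^\alpha_1[Z]$ is a finite sum of derivatives of lower order coefficients $F_1^{\alpha_0}$, taken in directions $(G-G_1)*F^{\alpha_i}_\infty[Z]$ of lower order. The kernel $G-G_1$ is smooth and decays exponentially with all its derivatives.

By \eqref{eq:ind} at $r=1$ and induction, for all lower orders the norms $[F^{\alpha_i}_\infty[Z]]_{w,1}$ have bounded moments, uniformly in $w$. The same then holds for $F^\alpha_\infty[Z]-F^\alpha_1[Z]$. It also holds for $\eps^{-2\theta}$ times the differences between the two cut-offs. Lemma \ref{lem:ward} and stationarity now give $|\E F^\alpha_1[Z]|\lesssim1$, and likewise for the rescaled difference. By Lemma \ref{lem:av}, $|\E B^\alpha_\ell[Z]|\lesssim\ell^{y-y_Q-}$. Integrating from $r$ to one and using $y\leq y_Q$, we get
\begin{equation}\label{eq:meanF}
|\E F^\alpha_r[Z]|\lesssim r^{y-y_Q-}.
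\end{equation}

Note that $d_Q\leq2-y<2$, so \eqref{eq:W} applies. For each term $\cF$ of \eqref{eq:duh}, at scale $\ell$, put $\cF^\circ=\cF-(\E\cF[Z])W^\eps_Q$. By Lemma \ref{lem:av} and \eqref{eq:W}, $\cF^\circ=O_\ell(\ell^{y-2-})$. The mean of $\cF^\circ[Z+c+p(\cdot-x)](t,x)$ vanishes at $p=0$, and it is even in $p$ by reflection symmetry. So $\cF^\circ$ is centred. Lemma \ref{lem:av} with $\gamma$ close to $2$ gives
\[
F^\alpha_r=(\E F^\alpha_r[Z])\,W^\eps_Q+O_r(r^{y-2-}).
\]
Together with \eqref{eq:W} and \eqref{eq:meanF}, this completes the proof of \eqref{eq:ind}.

\emph{The random constant.} It remains to make the bounds simultaneous. Let $r$ be dyadic. For $\ell\in[r,2r]$ we write $F^\alpha_\ell=F^\alpha_r+\int_r^\ell B^\alpha_s\frac{ds}s$. The bounds on $B^\alpha_s$ show that \eqref{eq:ind} still holds with a supremum over such $\ell$ inside the $L^p$ norm.

After increasing $N$, it suffices to let $z$ range over a parabolic grid with mesh comparable to $r$. The constant part of $A$ does not affect the norms, and a change of slope by $O(1/r)$ can be absorbed into $h$. So $O(r^{-4n})$ slopes suffice to cover $|\partial_{x_i}A|\leq r^{-3}$. By telescoping, it suffices to prove the first bound of \eqref{eq:stoch} for $\eps=r$, and the second for $\eps'=\eps/2$ with $\eps\leq r$.

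Since $y-2\theta>k\delta$, the bounds \eqref{eq:ind} are better than the required ones by a positive power of $r$. In the second bound they are also better by a factor $\eps^\theta$. Divide each norm by its required deterministic bound, including the weight $\wt^{\eta\delta/4}$. For large $p$, the sum of the $p$-th powers of these quotients over $r$, $\eps$, the grid points and the slopes has finite expectation. Their supremum therefore has moments of all orders. The same argument applies to the smooth stationary Gaussian field $S$. This defines $X$ and proves Proposition \ref{prop:stoch}. \qed

\end{document}
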